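\documentclass[letterpaper]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Uniqueness of Koebe uniformization]{Uniqueness of Koebe uniformization, John domains, and transboundary removability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{circle domain, conformal rigidity, John domain, removability, transboundary modulus}
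\subjclass[2020]{Primary 30C20; Secondary 30C35, 46E35}

\begin{document}

\begin{abstract}
We prove that the conformal map from a planar John domain onto a circle domain is unique up to M\"obius transformations. This answers a question of Karafyllia and Ntalampekos. The proof rests on a necessary and sufficient condition for the conformal rigidity of an arbitrary circle domain: its boundary must be removable for the functions that have finite Dirichlet integral and square-summable oscillations at the complementary components.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is uniqueness in Koebe's uniformization problem. Our first result concerns John domains in the plane.

\begin{theorem}\label{thm:john}
Every John domain admits a conformal map onto a circle domain, and this map is unique up to postcomposition with a M\"obius transformation.
\end{theorem}

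The existence statement is the main theorem of Karafyllia and Ntalampekos \cite{KN}, who leave uniqueness as an open problem. We deduce uniqueness from Theorem \ref{thm:main} below, which characterizes it without any geometric hypothesis.

\subsection{Background}
A \emph{circle domain} is a domain in $\widehat\C$ all of whose complementary components are closed round disks or points. Koebe conjectured that every domain is conformally equivalent to a circle domain, and he proved this in the finitely connected case. He and Schramm \cite{HS93} treated countably connected domains, and Schramm \cite{Sch} treated cofat domains by means of transboundary modulus. A proof of the full conjecture has recently been announced by OpenAI \cite{OA1}.

Uniqueness can fail. A circle domain is \emph{rigid} if every conformal map from it onto a circle domain is a M\"obius transformation. Thus a uniformizing map is unique exactly when its image is rigid. Rigidity is known for circle domains that are countably connected \cite{HS93}, that have boundary of $\sigma$-finite length \cite{HS94}, that satisfy a quasihyperbolic condition \cite{NY20}, or whose point components are countably negligible for extremal distance \cite{Nt23}. According to \cite{OA2}, it suffices that the boundary be conformally removable. Building on that work, Ntalampekos \cite[Theorem 1.10]{Nt26} requires only that the compact sets of point components be conformally removable. These results characterize rigidity when there are no disks. In general, however, Rajala's example \cite{Raj} shows that removability in this sense is not necessary. See \cite{NY26} for a survey.

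A domain $\Omega\subset\C$ is a \emph{John domain} if there is $L\ge1$ such that any two of its points are joined by a curve $\gamma$ in $\Omega$ with the following property: each point $z$ of $\gamma$ cuts $\gamma$ into two subcurves, one of which has length at most $L\dist(z,\partial\Omega)$. Uniqueness is known for the subclass of inner uniform domains \cite{KN24}, whose circle models are uniform domains. The circle model of a John domain need not even be a John domain \cite[Section 1.2]{KN}, so the criteria above do not apply directly.

\subsection{A characterization of rigidity}
For a domain $\Omega\subset\widehat\C$ let $\cC(\Omega)$ be the set of its complementary components, which we call \emph{ends}. Collapsing each end to a point produces the space $\hat\Omega=\Omega\cup\cC(\Omega)$, which is a topological sphere by Moore's theorem. A conformal map $f$ between domains induces a homeomorphism $\hat f$ between the corresponding spheres.

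For $u\colon\Omega\to\R$ and $x\in\hat\Omega$, let $I_x(u)$ be the closed interval between the lower and upper limits of $u$ at $x$, and let $\osc(u,x)$ be its length. The \emph{transboundary Dirichlet space} $\cD(\Omega)$ consists of the bounded, locally Lipschitz functions on $\Omega$ with
\[
E(u)=\int_\Omega|\nabla u|^2+\sum_{p\in\cC(\Omega)}\osc(u,p)^2<\infty.
\]
This energy is conformally invariant. It is the analogue for functions of the mass in Schramm's transboundary modulus.

\begin{definition}
Let $D$ be a circle domain containing $\infty$. We call $\partial D$ \emph{transboundary removable} if for every $u\in\cD(D)$ the inequality
\begin{equation}\label{eq:ug}
|u(x)-u(y)|\le\int_{[x,y]\cap D}|\nabla u|\,ds+\sum_{p\cap[x,y]\ne\emptyset}\osc(u,p)
\end{equation}
holds for all pairs $x,y\in D$ on almost every horizontal line and on almost every vertical line.
\end{definition}

Only countably many ends contribute to the sum. The condition says that the remaining point components cannot carry any variation of $u$.

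\begin{theorem}\label{thm:main}
A circle domain $D$ containing $\infty$ is rigid if and only if $\partial D$ is transboundary removable.
\end{theorem}

This may be viewed as a corrected form of the conjecture of He and Schramm \cite{HS94} that rigidity is equivalent to removability of the boundary. Together with the existence theorem of \cite{OA1}, it gives a criterion for uniqueness for every planar domain.

\subsection{Proof strategy}
The sufficiency in Theorem \ref{thm:main} is proved in Section \ref{sec:dirichlet}. Inequalities like \eqref{eq:ug} for conformal maps are central in \cite{NY20,Nt23}. We pass from such an inequality to rigidity by comparing a flux with two areas, as in the last step of \cite{OA2}.

In Section \ref{sec:john} we verify the condition for the circle model of a John domain $\Omega$. The argument of Jones and Smirnov \cite{JS} gives the analogue of \eqref{eq:ug} on almost every curve in the plane of $\Omega$. We carry it over to the circle model through finitely connected approximations. The errors are controlled by the packing and shadow properties from \cite{KN}.

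The necessity, proved in Section \ref{sec:necessity}, is the longest part. Given $u\in\cD(D)$, we construct a conformal map onto a circle domain in which a function close to $u$ satisfies \eqref{eq:ug}. If $D$ is rigid, this map is the identity. As in \cite{NR} and \cite[Theorem 1.3]{KN}, the map is a limit of uniformizations of an exhaustion. The general framework is that of \cite{OA1,OA2}: functions with square-summable oscillations, compatibility expressed by sets of area zero, and barriers of small energy that force the limit to be a circle domain. The case of continuous functions and totally disconnected boundaries is \cite[Theorem 5.1]{OA2}. The construction of \cite{OA1} can retain prescribed functions, and it may offer another route to the necessity.

We obtain the barriers in a different way, from a convex extremal problem related to uniformization by squares \cite{Bonk}. The conjugate of the extremal function turns out to be compatible with all monotone functions at once, and the round geometry of $D$ shows that it has square-summable oscillations. No theorem of \cite{OA1,OA2} is used in our proofs.

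\section{Transboundary Dirichlet functions}\label{sec:dirichlet}

\subsection{Conventions}
Fix a metric on $\hat\Omega$. A \emph{hole} is a Jordan region in $\hat\Omega$ that contains an end and is bounded by an analytic curve in $\Omega$. A \emph{cover} is a finite family of holes with disjoint closures that together contain all ends. Its \emph{core} is the complement of their union. A \emph{cutoff} is a function $\zeta\colon\hat\Omega\to[0,1]$ that is smooth in $\Omega$ and is identically $0$ or $1$ near each end.

The set $\cC(\Omega)$ is compact and totally disconnected. This has the following standard consequences; see \cite[Section 13]{Moise}.
\begin{itemize}
\item There are covers of arbitrarily small mesh, and any two disjoint compact sets are separated by a cutoff.
\item If $O\subsetneq\hat\Omega$ is open and connected, then $O\cap\Omega$ is connected. If the ends in $O$ form a non-empty compact set, they lie in a hole with closure in $O$.
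\end{itemize}

We write $\osc_Su=\diam u(S\cap\Omega)$, and $|\nabla u|$ denotes the pointwise Lipschitz constant. An end $p$ is an \emph{atom} of $u$ if $\osc(u,p)>0$. At any other end, $u$ has a limit $u(p)$. We will often use that disjoint disks $q$ meeting $\D(z,2r)$ satisfy
\begin{equation}\label{eq:fat}
\sum_q\min\{\diam q,r\}^2\le Cr^2.
\end{equation}

\subsection{The upper gradient inequality}
Part (2) of the next lemma is a version of a criterion in \cite[Section 2]{OA1}.

\begin{lemma}\label{lem:arc}
Let $u\in\cD(\Omega)$, and let $\gamma$ be a curve in $\hat\Omega$ that is locally rectifiable in $\Omega$ and has endpoints $x,y\in\Omega$. Let $Z$ be the set of values of $u$ at the ends on $\gamma$ that are not atoms.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item If $Z$ has measure zero, then $|u(x)-u(y)|\le\int_{\gamma\cap\Omega}|\nabla u|\,ds+\sum_{p\in\gamma}\osc(u,p)$.
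\item Suppose that $\gamma$ is a Jordan arc carrying a finite measure $\nu$ that is concentrated on $\Omega$ and countably many ends. If $|u(x')-u(y')|\le\nu(\beta)$ for every subarc $\beta$ with endpoints $x',y'\in\Omega$, then $Z$ has measure zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By connectedness, every number between $u(x)$ and $u(y)$ lies in $I_z(u)$ for some $z\in\gamma$. This gives (1). For (2), cover the ends on $\gamma$ that have no $\nu$-mass by disjoint open subarcs $\beta_i$ with $\sum\nu(\beta_i)<\varepsilon$. Points of $\Omega$ are dense in $\gamma$, so the values of $u$ on $\beta_i$ lie in an interval of length $\nu(\beta_i)$.
\end{proof}

\begin{lemma}[Passage to the limit]\label{lem:limit}
Let $u\in\cD(\Omega)$, and let $f$ map $\Omega$ conformally onto a circle domain $D\ni\infty$. Let $f_n$ be conformal maps of domains $\Omega_n\subset\Omega$ that eventually contain each compact subset of $\Omega$, with $f_n\to f$ locally uniformly. Let $F_n$ be finite sets of ends, and let $B_n(p)$, $p\in F_n$, be disjoint closed disks in a fixed bounded set, such that $B_n(p)\to\hat f(p)$ along the indices with $p\in F_n$. Suppose that on almost every line $\{\im z=t\}$ the function $u_n=u\circ f_n^{-1}$ satisfies
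\[
|u_n(x)-u_n(y)|\le\int_{[x,y]\cap f_n(\Omega_n)}|\nabla u_n|\,ds+\sum_{B_n(p)\cap[x,y]\ne\emptyset}\osc(u,p)+e_n(t),
\]
where $e_n\ge0$ and $\int e_n\,dt\to0$. Then $u\circ f^{-1}$ satisfies \eqref{eq:ug} on almost every horizontal line. The same holds for vertical lines.
\end{lemma}

\begin{proof}
Integrate over the horizontal segments of a rectangle $R=[x_1,x_2]\times[t_1,t_2]$ whose vertical sides lie in $D$. The left side converges to the corresponding integral for $u\circ f^{-1}$. So does the first term on the right, since it equals $\int_{\Omega_n}|\nabla u|\,\chi_R(f_n)|f_n'|$ and the functions $\chi_R(f_n)|f_n'|$ are bounded in $L^2$ and converge almost everywhere.

In the second term, $\osc(u,p)$ is multiplied by the height of $B_n(p)\cap R$. These heights are bounded in $\ell^2$, and for each $p$ their upper limit is at most the height of $\hat f(p)\cap R$. We obtain the integrated form of \eqref{eq:ug}. Now differentiate in $t$ for rational $x_1,x_2$ and use the continuity of $u$.
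\end{proof}

\subsection{Removability implies rigidity}

\begin{proposition}\label{prop:sufficient}
If $\partial D$ is transboundary removable, then $D$ is rigid.
\end{proposition}

\begin{proof}
Let $g$ map $D$ conformally onto a circle domain, normalized by $g(z)=z+O(1/z)$ at $\infty$. Let $r_p$ and $r_p'$ be the radii of $p$ and $\hat g(p)$, and let $c_p'$ be the center of $\hat g(p)$. Both families of radii are square summable. Hence $\re g$ and $\im g$ belong to $\cD(D)$ once they are cut off near $\infty$.

Extend $g$ to a function $V$ on $\C$ by setting $V=c_p'$ on $p$. By \eqref{eq:ug}, on almost every horizontal or vertical line the increments of $V$ are dominated by a constant multiple of the measure $|g'|\chi_D\,ds+\sum r_p'\delta_{\partial p}$, where $\delta_{\partial p}$ counts the points of $\partial p$ on the line. Since $\sum r_pr_p'<\infty$, it follows that $V\in BV_{\rm loc}(\C)$ and that its derivative is concentrated on $D$ and on the boundary circles \cite[Section 3.11]{AFP}.

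The outer trace $V^+$ on a circle $\partial p$ takes values in $\hat g(p)$. Thus, with $n$ the outer normal, the measure $\partial V=\frac12(\partial_x-i\partial_y)V$ satisfies
\[
|\partial V(p)|=\Big|\frac12\int_{\partial p}(V^+-c_p')\,\bar n\,ds\Big|\le\pi r_pr_p'.
\]
For large $R$ we also have $\partial V(\D(0,R))=\frac12\int_{|z|=R}g\,\bar n\,ds=\pi R^2$. Put $D_R=D\cap\D(0,R)$. Then
\[
\re\int_{D_R}g'\ge\pi R^2-\pi\sum r_pr_p'.
\]
The area of $D_R$ is at most $\pi R^2-\pi\sum r_p^2$, and the area theorem gives $\int_{D_R}|g'|^2\le\pi R^2-\pi\sum(r_p')^2$. Therefore
\[
\int_{D_R}|g'-1|^2\le-\pi\sum(r_p-r_p')^2\le0,
\]
and $g$ is the identity.
\end{proof}

\section{John domains}\label{sec:john}

Let $\Omega\subset\C$ be a John domain. Diameters are Euclidean unless stated otherwise, and $d_p=\diam p$. We need three facts from \cite[Propositions 2.4 and 2.7, Theorem 3.10 and its proof]{KN}.
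\begin{enumerate}[label=(J\arabic*)]
\item\label{J1} For each $a\ge1$, the number of ends of diameter at least $r/a$ that meet a disk of radius $r$ is bounded in terms of $a$ and $L$.
\item\label{J2} There is $k\ge 1$ such that each non-degenerate end $p\not\ni\infty$ has an associated disk $B_p$, with $\diam B_p\le kd_p$, $p\subset kB_p$, and $\sum_p\chi_{B_p}\le k$.
\item\label{J3} Only finitely many ends have spherical diameter greater than $1/j$. Let $F_j$ be the set of these ends, and let $f_j$ map the complement of their union conformally onto a circle domain $D_j$, fixing three given points of $\Omega$. Every subsequence of $(f_j)$ has a further subsequence converging in $\Omega$ to a conformal map $f$ onto a circle domain. Along it, $\hat f_j(q)\to\hat f(q)$ for each non-degenerate end $q$. Moreover, $\hat f(q)$ is a point exactly when $q$ is a point.
\end{enumerate}
We also use Bojarski's inequality \cite{Boj}: $\|\sum t_i\chi_{\lambda B_i}\|_2\le C(\lambda)\|\sum t_i\chi_{B_i}\|_2$ for disks or squares $B_i$ and numbers $t_i\ge0$.

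\begin{lemma}\label{lem:john}
For each $u\in\cD(\Omega)$ there is a non-negative Borel function $G\in L^2(\C)$ such that
\[
|u(x)-u(y)|\le\int_{\gamma\cap\Omega}|\nabla u|\,ds+\sum_{p\cap\gamma\ne\emptyset}\osc(u,p)
\]
for every rectifiable curve $\gamma$ in $\C$ with endpoints $x,y\in\Omega$ and $\int_\gamma G\,ds<\infty$.
\end{lemma}

\begin{proof}
For a Whitney square $Q$ of $\Omega$, let $s_Q$ be its side length and $u_Q$ the mean of $u$ over $Q$. Let $g_Q$ be the mean of $|\nabla u|$ over the union of the squares touching $Q$. Then $\sum s_Q^2g_Q^2<\infty$, and $|u_Q-u_{Q'}|\le Cs_Qg_Q$ when $Q'$ touches $Q$.

Let $\xi\in\partial\Omega\cap\C$. Join points tending to $\xi$ to a fixed point by John curves, parametrized by arclength, and pass to a limit. This yields a curve $\beta\colon(0,s_0]\to\Omega$ with $|\beta(s)-\xi|\le s\le L\dist(\beta(s),\partial\Omega)$. Following $\beta$, we find a chain of consecutively touching squares $Q_i\to\xi$ with $\xi\in\lambda Q_i$, where $\lambda=\lambda(L)$. By Bojarski's inequality, $G=\sum g_Q\chi_{2\lambda Q}$ lies in $L^2(\C)$.

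Let $\gamma$ be non-constant with $\int_\gamma G\,ds<\infty$. Let $O_\delta$ be the union of the closed intervals between $u_Q$ and $u_{Q'}$, over all touching $Q,Q'$ with $s_Q<\delta$ and $\lambda Q\cap\gamma\ne\emptyset$. For small $\delta$ its measure is at most $C\int_\gamma\sum_{s_Q<\delta}g_Q\chi_{2\lambda Q}\,ds$, which tends to $0$ with $\delta$. If an end $p$ meets $\gamma$ and is not an atom, take $\xi\in\gamma\cap\partial p$. Then $u(p)=\lim u_{Q_i}$ lies in the closure of one of the countably many components of $O_\delta$. So these values form a null set, and Lemma \ref{lem:arc} (1) applies.
\end{proof}

Theorem \ref{thm:john} is contained in the following statement.

\begin{theorem}
Let $\Omega\subset\C$ be a John domain. The whole sequence $(f_j)$ in \ref{J3} converges to a conformal map $f$ onto a rigid circle domain. In particular, every conformal map from $\Omega$ onto a circle domain differs from $f$ by a M\"obius transformation, and it matches the point components of the two complements.
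\end{theorem}

\begin{proof}
Pass to a subsequence with limit $f$. Compose all maps with a M\"obius transformation that sends one of the fixed points, $z_*$, to $\infty$. By Proposition \ref{prop:sufficient} and \ref{J3}, it suffices to prove \eqref{eq:ug} for $u\circ f^{-1}$ whenever $u\in\cD(\Omega)$. We treat horizontal lines.

We may assume that $u$ vanishes near the end $q_\infty$ containing $\infty$. Indeed, multiplying a general $u$ by cutoffs then gives \eqref{eq:ug} on the segments that miss $\hat f(q_\infty)$. A segment that meets this set is handled by approaching it from both sides.

Put $a_p=\osc(u,p)$, let $S_j$ be the set of non-degenerate atoms outside $F_j$, and let $\tau_j^2=\sum_{p\in S_j}a_p^2$. Then $\tau_j\to0$. For $p\in S_j$ let $\Delta_p$ be a closed disk of radius $2d_p$ centered on $p$. The atoms lie in a fixed bounded set, so $d_p\le C/j\le Cd_q$ for $p\in S_j$ and $q\in F_j$. By \ref{J1}, each $\Delta_p$ meets boundedly many $q\in F_j$. Define
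\[
\rho_j=\sum_{p\in S_j}\frac{a_p}{d_p}\chi_{\Delta_p},\qquad b_q=\sup\{a_p:p\in S_j,\ \Delta_p\cap q\ne\emptyset\}\quad(q\in F_j),
\]
with $\sup\emptyset=0$. Then $\sum b_q^2\le C\tau_j^2$. By \ref{J2} and Bojarski's inequality, $\|\rho_j\|_2\le C\tau_j$. For large $j$ the disks $\Delta_p$ avoid a fixed neighborhood of $z_*$, and $f_j$ is uniformly bounded outside that neighborhood.

The line $\{\im z=t\}$ meets $D_j$ in finitely many intervals. Let $\alpha$ range over their preimages under $f_j$, and put
\[
e_j(t)=\sum_\alpha\ \sum_{p\in S_j,\ p\cap\alpha\ne\emptyset}a_p.
\]
For almost every $t$, the arcs $\alpha$ avoid $\infty$ and the degenerate atoms, and Lemma \ref{lem:john} applies to their compact subarcs with endpoints in $\Omega$. Points of $f_j(\Omega)$ on the line accumulate at each finite endpoint of an interval, because each $q\in F_j$ is a full component of $\widehat\C\setminus\Omega$. Hence the inequality of Lemma \ref{lem:limit} holds with $\Omega_j=\Omega$, $B_j(q)=\hat f_j(q)$, and this $e_j$.

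It remains to estimate $e_j$. Suppose that $p\in S_j$ meets $\alpha$. If $\alpha\not\subset\Delta_p$, then $\alpha\cap\Delta_p$ has length at least $d_p$. If $\alpha\subset\Delta_p$, then $d_p\ge\frac14\diam\alpha$, and by \ref{J1} this happens for boundedly many $p$. In this second case the interval $f_j(\alpha)$ is bounded, its right endpoint lies on a disk $\hat f_j(q)$, and $a_p\le b_q$. Therefore
\[
e_j(t)\le\sum_\alpha\int_\alpha\rho_j\,ds+C\sum_{q\in F_j,\ t\in\im\hat f_j(q)}b_q.
\]
Integrating in $t$ and using the Cauchy--Schwarz inequality, we get $\int e_j\,dt\le C\tau_j\to0$. Lemma \ref{lem:limit} completes the proof.
\end{proof}

\section{Rigidity implies removability}\label{sec:necessity}

In this section $D\ne\widehat\C$ is a circle domain containing $\infty$, and we write $\cC=\cC(D)$ and $\cD=\cD(D)$. The closures of all holes avoid $\infty$.

\subsection{Monotone functions}
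For $u\in\cD$ let $L_t(u)=\{x\in\hat D:t\in I_x(u)\}$. This set is compact. Its complement consists of the open sets $L_t^-(u)$ and $L_t^+(u)$ on which $I_x(u)$ lies below and above $t$, respectively.

We call $u$ \emph{monotone} if the subsets $\{u<t\}$ and $\{u>t\}$ of $D$ are connected or empty for every $t$. No closed round disk separates an open round disk, so $D$ meets every open round disk of $\widehat\C$ in a connected set. Hence $-\min\{|z-z_*|,R\}$ is monotone for all $z_*\in\C$ and $R>0$.

\begin{lemma}\label{lem:level}
If $u$ is monotone, then for almost every $t\in(\inf u,\sup u)$ the set $L_t(u)$ is a Jordan curve with sides $L_t^\pm(u)$, and $L_t(u)\cap D$ has finite spherical length.
\end{lemma}

\begin{proof}
The length is finite for almost every $t$ by the coarea formula. Discard also the infima and suprema of $u$ over the members of a countable base of $\hat D$. Then $L_t$ is the common boundary of the connected sets $L_t^\pm$, so it is a continuum.

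If $L_t$ were not locally connected, it would contain infinitely many disjoint continua of diameter at least some $\varepsilon>0$. Each of them meets the core of a fixed cover of mesh less than $\varepsilon$, and so has length bounded below in $D$. This is impossible (compare \cite[Section 2]{OA1}). Being locally connected, $L_t$ contains a Jordan curve separating $L_t^-$ from $L_t^+$ \cite[Chapter VI]{Why}. That curve must contain their common boundary.
\end{proof}

We orient $L_t(u)$ so that $L_t^+(u)$ lies on its right.

\begin{lemma}[Monotonization]\label{lem:mono}
Let $u\in\cD$ and let $z_0,z_1\in D$ satisfy $u(z_0)<u(z_1)$. There is a monotone $u^*\in\cD$ with the following properties.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item $u(z_0)=u^*(z_0)\le u^*\le u^*(z_1)=u(z_1)$.
\item $\osc_Su^*\le\osc_Su$ for each path connected $S\subset D$. In particular, $|\nabla u^*|\le|\nabla u|$ almost everywhere and $\osc(u^*,p)\le\osc(u,p)$ for all $p$.
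\item $L_t(u^*)\subset L_t(u)$ for almost every $t$.
\item If $s<t$, and $x$ is joined to $z_0$ by a path in $\{u\le s\}$ while $y$ is joined to $z_1$ by a path in $\{u\ge t\}$, then $u^*(x)\le s$ and $u^*(y)\ge t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Truncate $u$ to the interval $[u(z_0),u(z_1)]$ and set
\[
u'(z)=\inf_{\gamma\colon z_0\to z}\max_\gamma u,\qquad u^*(z)=\sup_{\gamma\colon z_1\to z}\min_\gamma u',
\]
where $\gamma$ ranges over paths in $D$. We have $u\le u'$ and $u^*\le u'$. Properties (1), (2), and (4) follow by concatenating paths.

The sets $\{u'<t\}$ and $\{u^*>t\}$ are empty or are components of $\{u<t\}$ and $\{u'>t\}$, respectively. Suppose that $u^*(z)<s<t\le u'(z)$. The component of $\{u'>s\}$ containing $z$ lies in $\{u^*\le s\}$ and has a boundary point in $\{u'<t\}$. Hence $\{u^*<t\}$ is connected too.

Finally, $u'$ is locally constant where $u'>u$, and $u^*$ is locally constant where $u^*<u'$. So $u^*(z)=u(z)$ unless $u^*(z)$ belongs to a certain countable set. Points of $D$ are dense in every Jordan curve, so (3) follows from Lemma \ref{lem:level}.
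\end{proof}

\subsection{Covers adapted to several functions}
Following \cite{OA2}, we call $u,u'\in\cD$ \emph{compatible} if $(u,u')$ maps the set of ends that are atoms of neither function onto a set of area zero. The image is an analytic set, so Fubini's theorem applies to it. By Lemma \ref{lem:mono} (3), compatibility is preserved when either function is replaced by a monotonization. The next lemma plays the role of the transfer theorem of \cite{OA1}.

\begin{lemma}\label{lem:cover}
Let $U_1,\dots,U_l$ be monotone and pairwise compatible, and let $\eta>0$.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item There is a finite set $F\subset\cC$ with the following property. Given neighborhoods of the points of $F$, there is a cover of mesh less than $\eta$ in which these points lie in distinct holes contained in the given neighborhoods, while the remaining holes $H$ satisfy $\sum_H\sum_i(\osc_HU_i)^2<\eta$.
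\item Each end $p$ has arbitrarily small neighborhoods $O$ for which $O\cap D$ is covered by the closures of finitely many connected open sets $A\subset O\cap D$ with $p\in\overline A$ and $\osc_AU_i\le\eta$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a cover of mesh less than $\eta$, and let $Y$ be the union of its holes. Let $0<\delta<\min\{1,\eta\}$, and choose $s_1,\dots,s_l$ independently and uniformly in $[0,\delta)$. Let $G$ be the union of $\partial Y$ with the parts in $Y$ of the sets $L_t(U_i)$, $t\in s_i+\delta\mathbb Z$. Almost surely the non-empty ones among these sets are Jordan curves. Their number, and the expected number of their intersections with $\partial Y$, are $O(1/\delta)$.

Let $n(x)$ be the number of curves through $x$. Adding the arcs one at a time, we see that the number $N$ of \emph{faces}, that is, of components of $Y\setminus G$, satisfies
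\[
\mathbb EN\le O(1/\delta)+\mathbb E\sum_{x\in Y}(n(x)-1)_+.
\]
By the area formula, the points of $D$ contribute at most $\delta^{-2}\sum_{i<j}\int_{Y\cap D}|\nabla U_i||\nabla U_j|$. By compatibility, the ends that are not atoms almost surely contribute nothing. For an atom $p$ put $o_p=\sum_i\osc(U_i,p)$, so that $\mathbb En(p)=o_p/\delta$. If $o_p<\delta$, two curves through $p$ must come from different functions. Hence $p$ contributes at most $\delta^{-2}\min\{\delta o_p,o_p^2\}$. Now $\sum_p\min\{\delta o_p,o_p^2\}\to0$ as $\delta\to0$. Choosing first the cover, then $\delta$, and then the $s_i$, we can therefore arrange that $G$ is a finite graph and that $25lN\delta^2<\eta$.

Each $U_i$ oscillates by at most $\delta$ on each face. After a homeomorphism of the sphere, $G$ is polygonal \cite[Section 10]{Moise}. In this model, small disks about $p$ are divided by $G$ into finitely many sectors, which proves (2).

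Let $F$ be the set of ends at which some $U_i$ has oscillation greater than $\delta$. These ends lie on $G$. In the polygonal model, declare a very small disk about each of them to be a new face, and remove it from the old faces. The trimmed faces are connected. Every point in the closure of a trimmed face has a neighborhood on which each $U_i$ oscillates by at most $2\delta$. Hence each $U_i$ oscillates by at most $5\delta$ on a neighborhood of that closure.

We now move the graph off $\cC$ by an arbitrarily small homeomorphism. This can be done separately inside the holes of a very fine cover, since the graph is nowhere dense and the ends in a hole form a compact subset of it. In each resulting face that contains ends, choose a hole containing all of them. These holes form the cover required in (1).
\end{proof}

\subsection{An extremal problem}\label{sec:extremal}
Fix distinct points $z_0,z_1\in D$, and call $w\in\cD$ \emph{normalized} if $w(z_0)=0\le w\le1=w(z_1)$. For a normalized $u$ and a cover $\cH$, let $\cW(u,\cH)$ be the set of normalized $w$ such that
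\[
\osc_Sw\le\osc_Su\quad\text{whenever $S$ is a hole of $\cH$ or a path in its core.}
\]
Let $\cH_1,\dots,\cH_k$ be covers whose closed holes avoid $z_0$ and $z_1$, with each closed hole of $\cH_{j+1}$ inside a hole of $\cH_j$. We consider a non-empty class
\begin{equation}\label{eq:class}
\cW=\bigcap_{j=1}^k\cW(u_{j-1},\cH_j),\qquad m=\inf_{\cW}E.
\end{equation}
It is convex and is closed under monotonization with respect to $z_0,z_1$. Fix a minimizing sequence $(w_n)$ of monotone functions in $\cW$.

Since $\osc(\cdot,p)$ is a seminorm, the parallelogram law gives
\begin{equation}\label{eq:parallel}
\|\nabla w-\nabla w'\|_2^2+\|\osc(w,\cdot)-\osc(w',\cdot)\|_{\ell^2}^2\le2E(w)+2E(w')-4m
\end{equation}
for $w,w'\in\cW$. Thus $\nabla w_n\to\nabla h$ in $L^2(D)$ and $\osc(w_n,\cdot)\to(a_p)$ in $\ell^2(\cC)$, and these limits do not depend on the minimizing sequence. After passing to a subsequence, $w_n\to h$ in $W^{1,2}_{\rm loc}(D)$ and almost everywhere. We may also assume that $I_p(w_n)$ converges to an interval $I_p$ of length $a_p$ whenever $a_p>0$.

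For each $H\in\cH_k$ fix a hole $H'$ with $\overline{H'}\subset H$ that contains the same ends. Fix also a cutoff $\zeta_H$ that is supported in $H$ and equals $1$ near $\overline{H'}$. We work in one hole $H$ until Section \ref{sec:construction}.

\begin{lemma}\label{lem:variation}
The function $h$ is harmonic in $H\cap D$ and has a single-valued conjugate $v$ there. Every $\varphi\in\cD$ with support compact in $H$ satisfies
\begin{equation}\label{eq:first}
\Big|\int_Dd\varphi\wedge dv\Big|\le\sum_pa_p\osc(\varphi,p).
\end{equation}
Moreover,
\begin{equation}\label{eq:flux}
\int_Dd(\zeta_Hh)\wedge dv=-\sum_{p\in H}a_p^2,\qquad\int_{\partial H'}h\,dv=\int_{H'\cap D}|\nabla h|^2+\sum_{p\in H}a_p^2.
\end{equation}
\end{lemma}

\begin{proof}
If we truncate $w_n+\varepsilon\varphi$ on $H$ to the interval $[\inf_Hw_n,\sup_Hw_n]$, we obtain a member of $\cW$ without increasing the energy. So $E(w_n+\varepsilon\varphi)\ge m$ for all $\varepsilon\in\R$. Letting $n\to\infty$ and then $\varepsilon\to0^\pm$ gives $|\int\nabla h\cdot\nabla\varphi|\le\sum a_p\osc(\varphi,p)$. Hence $h$ is harmonic. Testing with cutoffs shows that it has no flux through any Jordan curve in $H\cap D$. Thus $v$ exists and \eqref{eq:first} holds.

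The choice $\varphi=\zeta_Hw_n$ multiplies the oscillations at the ends in $H$ by exactly $1+\varepsilon$, for small $|\varepsilon|$. This yields the first identity in \eqref{eq:flux}. The second follows by integrating by parts in $H\setminus H'$.
\end{proof}

For a subset $S\subset H$ of a curve put
\[
\ell(S)=\int_{S\cap D}|\nabla v|\,ds+\sum_{p\in S}a_p.
\]
An oriented Jordan curve $\Gamma$, locally rectifiable in $D$, is \emph{good} if $\ell(\Gamma\cap H)<\infty$ and $|v(x)-v(y)|\le\ell(\beta)$ for each subarc $\beta\subset H$ with endpoints $x,y\in D$. The increments of $v$ then define a signed measure $\lambda_\Gamma$ on $\Gamma\cap H$ with $|\lambda_\Gamma|\le\ell$.

\begin{lemma}\label{lem:good}
Almost every level curve of every monotone function $U\in\cD$ is good.
\end{lemma}

\begin{proof}
Write $L_t=L_t(U)$. The coarea formula and the Cauchy--Schwarz inequality give $\int\ell(L_t\cap H)\,dt<\infty$. Let $\zeta$ be a cutoff supported in $H$, and let $\chi$ be Lipschitz and non-decreasing. Since $d\zeta$ has compact support in $D$,
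\[
\int_Dd(\zeta\chi(U))\wedge dv=\int_D\chi'(U)\,dU\wedge d(\zeta v)=\int\chi'(t)\int_{L_t\cap D}d(\zeta v)\,dt.
\]
By \eqref{eq:first}, the absolute value of this is at most $\int\chi'(t)\sum_{p\in L_t}\zeta(p)a_p\,dt$. Hence, for almost every $t$,
\[
\Big|\int_{L_t\cap D}d(\zeta v)\Big|\le\sum_{p\in L_t}\zeta(p)a_p.
\]
We may require this simultaneously for the members supported in $H$ of a countable family of cutoffs that separates all pairs of disjoint compact sets.

Let $\beta\subset L_t\cap H$ run from $x\in D$ to $y\in D$. Prolong it slightly within $D$ at both ends to an open arc $\beta'$. Choose $\zeta$ equal to $1$ near $\beta$ and to $0$ near $L_t\setminus\beta'$. The inequality becomes $|v(x)-v(y)+\int_{\beta\cap D}dv|\le\sum_{p\in\beta}a_p$.
\end{proof}

A level curve of $w_n$ separates $z_0$ from $z_1$, so it does not lie in $\overline{H'}$. For almost every $t$ the set $L_t(w_n)\cap H'$ therefore consists of finitely many arcs $\beta$, each running from a point $\beta^-$ to a point $\beta^+$ of $\partial H'$. For Lipschitz functions $\chi$ on $\R$ and $g$ on $\partial H'$ we have
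\begin{equation}\label{eq:slices}
\int_{\partial H'}\chi(w_n)\,dg=\int\chi'(t)\sum_\beta\big(g(\beta^+)-g(\beta^-)\big)\,dt.
\end{equation}

The next lemma is where the circular shape of the ends is essential.

\begin{lemma}[Regularity of the conjugate]\label{lem:regular}
Suppose that $h$ is not constant in $H$.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item We have $\osc(v,p)\le a_p$ for each end $p\in H$. In particular, $\zeta_Hv\in\cD$.
\item For each $s$, every component of $\{v>s\}\cap H'$ or of $\{v<s\}\cap H'$ in $D$ has a limit point on $\partial H'$.
\item The function $\zeta_Hv$ is compatible with every monotone function.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: $v$ is almost increasing along the level curves of $w_n$.} For a good curve $\alpha=L_t(w_n)$ let $d_n(t)$ be the mass of the positive measure $\ell-\lambda_\alpha$ on $\alpha\cap H'$. By \eqref{eq:slices} and \eqref{eq:flux},
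\begin{equation}\label{eq:defect}
\int d_n\,dt=\int_{H'\cap D}|\nabla v||\nabla w_n|+\sum_{p\in H}a_p\osc(w_n,p)-\int_{\partial H'}w_n\,dv\longrightarrow0.
\end{equation}

\emph{Step 2: an estimate on small disks.} Let $p\in H$ be an end, and let $z_*\in\partial p\subset\C$. Put $U(z)=-\min\{|z-z_*|,1\}$, $\sigma_r=L_{-r}(U)$, and $\Delta_r=L_{-r}^+(U)$. For small $r$ we have $\overline{\Delta_r}\subset H'$. We claim that for almost every such $r$,
\begin{equation}\label{eq:disk}
\osc_{\Delta_r}v\le5\ell(\sigma_r).
\end{equation}

Fix a countable dense set $P\subset D$ on which $w_n\to h$. Consider the monotonizations of the functions $\min\{w_n-c,U\}$, $c\in\mathbb Q$, with base points in $P$. For almost every $r$, the curve $\sigma_r$ is good, and the conclusions of Lemmas \ref{lem:level}, \ref{lem:mono} (3), and \ref{lem:good} hold at the level $-r$ for all these countably many functions. Consider also the countably many sets
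\[
T=\{t\in(w_n(x_0),w_n(x_1)):L_t(w_n)\text{ is good and }d_n(t)<\eta\},
\]
where $x_0,x_1\in P$ and $\eta>0$ is rational. If $T$ has positive measure, then $\mathbb Q-T$ has full measure. So we may assume that $\mathbb Q-r$ meets every such $T$ of positive measure.

Let $A$ be a small disk in $\Delta_r\cap D$, and choose $x_0,x_1\in P\cap A$ with $h(x_0)<h(x_1)$. Given $\eta$, the set $T$ has positive measure for large $n$, by \eqref{eq:defect}. Pick $t=c-r\in T$ with $c\in\mathbb Q$, and let $\alpha=L_t(w_n)$. Let $\Gamma$ be the level curve at $-r$ of the monotonization of $\min\{w_n-c,U\}$ with respect to $x_0,x_1$. It is good, and it meets $A$ because it separates $x_0$ from $x_1$.

The curve $\Gamma$ lies in $\alpha\cup\sigma_r$ and in the closures of both $L_t^+(w_n)$ and $\Delta_r$. As $z_0$ lies in neither closure, one side of $\Gamma$ is contained in $L_t^+(w_n)\cap\Delta_r$. Orient $\Gamma$ with that side on its right. Then $\Gamma$ and $\alpha$ have the same orientation on $\Gamma\setminus\sigma_r$, so $\lambda_\Gamma=\lambda_\alpha$ there. Since $\lambda_\Gamma(\Gamma)=0$,
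\[
\ell(\Gamma\setminus\sigma_r)-\eta\le\lambda_\alpha(\Gamma\setminus\sigma_r)=-\lambda_\Gamma(\Gamma\cap\sigma_r)\le\ell(\sigma_r).
\]
Thus $\ell(\Gamma)\le2\ell(\sigma_r)+\eta$. Moreover, $\Gamma$ meets $\sigma_r\cap D$; otherwise $\Gamma=\alpha$, although $\alpha\not\subset H'$. Since $A$ and $\eta$ are arbitrary, every value of $v$ on $\Delta_r\cap D$ is within $2\ell(\sigma_r)$ of $v(\sigma_r\cap D)$. The latter set has diameter at most $\ell(\sigma_r)$, and \eqref{eq:disk} follows.

\emph{Step 3: $\zeta_Hv\in\cD$.} By \eqref{eq:fat}, as $\delta\to0$,
\begin{equation}\label{eq:short}
\Big(\frac1\delta\int_\delta^{2\delta}\ell(\sigma_r\setminus\{p\})\,dr\Big)^2\le C\int_{D\cap\D(z_*,2\delta)}|\nabla v|^2+C\sum_{\substack{q\ne p\\ q\cap\D(z_*,2\delta)\ne\emptyset}}a_q^2\longrightarrow0.
\end{equation}
Hence $\omega(z_*)=\lim_{r\to0}\osc_{\Delta_r}v$ is at most $5a_p$. If $p$ is a point, then $\osc(v,p)=\omega(z_*)$. If $p$ is a disk, take a circle that crosses $\partial p$ transversally at two given points. Almost every nearby concentric circle is good, by Lemma \ref{lem:good}. So $v$ takes values arbitrarily near the two points that differ by at most $a_p+o(1)$. In both cases,
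\begin{equation}\label{eq:chord}
\osc(v,p)\le a_p+2\sup_{\partial p}\omega\le11a_p.
\end{equation}
It follows that $v$ is bounded in $H'$ and that $\zeta_Hv\in\cD$.

\emph{Step 4: proof of \textup{(2)}.} Suppose that a component $A$ has no limit point on $\partial H'$. Put $\xi=\min\{|v-s|,1\}$ on $A$ and $\xi=0$ elsewhere. Then $\xi\in\cD$, $d\xi\wedge dv=0$, and $\xi\,dv$ is exact.

Let $F\subset\cC$ be finite. Let $c$ be a smooth function with values in $[0,1]$ that is locally constant near $\cC$ and equals the midpoint of $I_p(w_n)$ near each $p\in F$. Apply \eqref{eq:first} to $\varphi=\zeta_H(1-\xi)(w_n-c)$. For $p\in F$ we have $\osc(\varphi,p)\le\osc(w_n,p)$, and for all $p$ we have $\osc(\varphi,p)\le\osc(w_n,p)+\osc(\xi,p)$. The function $c$ does not contribute to the integral, since $(1-\xi)\,dv$ is exact and $d(\zeta_Hc)$ has compact support in $H\cap D$. Letting $F$ increase to $\{p:a_p>0\}$ and then $n\to\infty$, we obtain
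\[
\Big|\int_Dd(\zeta_Hh)\wedge dv-\int_A\xi|\nabla h|^2\Big|\le\sum_{p\in H}a_p^2.
\]
By \eqref{eq:flux} this forces $\nabla h=0$ on $A$, a contradiction.

\emph{Step 5: conclusion.} By (2), $\osc_{\Delta_r}v\le\osc_{\sigma_r}v\le\ell(\sigma_r\setminus\{p\})$ whenever $r$ is small and $\sigma_r$ is good. So $\omega=0$ by \eqref{eq:short}, and \eqref{eq:chord} gives (1). Part (3) follows from Lemma \ref{lem:good}, Lemma \ref{lem:arc} (2), and Fubini's theorem.
\end{proof}

Let $\Phi=h+iv$. For ends $p\in H$ with $a_p>0$ let $Q_p=I_p\times I_p(v)$. Define a measure on $\R^2=\C$ by
\begin{equation}\label{eq:mu}
\mu(S)=\int_{H'\cap\Phi^{-1}(S)}|\Phi'|^2+\sum_p\operatorname{area}(Q_p\cap S).
\end{equation}

\begin{lemma}[Bounded multiplicity]\label{lem:mult}
If $h$ is not constant in $H$, then each $Q_p$ is a square, and $\mu$ is at most a constant multiple of Lebesgue measure.
\end{lemma}

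\begin{proof}
Let $N$ be the winding number of the analytic curve $\Phi(\partial H')$. It is a bounded function. Let $\chi,\theta$ be non-decreasing $C^1$ functions. Apply Lemma \ref{lem:arc} to $\theta(\zeta_Hv)$ on each arc $\beta$ in \eqref{eq:slices}, and let $n\to\infty$. This gives
\[
\iint\chi'(t)\theta'(s)N(t,s)\,dt\,ds=\int_{\partial H'}\chi(h)\,d\theta(v)\le\int\chi'(t)\theta'(s)\,d\mu(t,s).
\]
Hence $N\,dt\,ds\le\mu$. On the other hand, \eqref{eq:flux} and Lemma \ref{lem:regular} (1) show that
\[
\mu(\R^2)=\int_{H'\cap D}|\nabla h|^2+\sum_{p\in H}a_p\osc(v,p)\le\int_{\partial H'}h\,dv=\iint N.
\]
So $\mu=N\,dt\,ds$, and $\osc(v,p)=a_p$ for all $p\in H$.
\end{proof}

\subsection{Barriers}
Let $\varepsilon_0>0$ be an absolute constant, to be fixed in the proof of Proposition \ref{prop:retain}. Let $W\colon H'\cap D\to\R^2$ be bounded. A \emph{barrier} for $W$ is a function $b=\zeta\cdot(\Psi\circ W)$, where $\zeta$ is a cutoff supported in $H'$ and $\Psi\in C_c^1(\R^2)$, such that for some end $p_b$ we have
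\begin{equation}\label{eq:barrier}
\int_D|\nabla b|^2+\sum_{q\ne p_b}\osc(b,q)^2<\varepsilon_0.
\end{equation}
We say that $W$ has \emph{enough barriers} if it has a finite family of barriers with the following property. For each end $p\in H$ and each cluster value $y$ of $W$ at $p$, some member of the family has $\zeta=1$ near $p$ and $\Psi=1$ near $y$.

\begin{lemma}\label{lem:barrier}
The identity map has enough barriers. If $h$ is not constant in $H$, there is $\varepsilon>0$ such that $(w,v)$ has enough barriers for every monotone $w\in\cW$ with $E(w)\le m+\varepsilon$.
\end{lemma}

\begin{proof}
We start with the second assertion. The minimizing sequence was arbitrary, and $v$ does not depend on it. So it suffices to show that $(w_n,v)$ has enough barriers for large $n$ along our subsequence. Constants in this proof may depend on the bound in Lemma \ref{lem:mult}.

Fix an end $p\in H$ and $y\in\R^2$. By Lemma \ref{lem:mult}, only finitely many squares $Q_q$ contain $y$. Choose a cutoff $\zeta$ supported in $H'$ that equals $1$ near $p$ and vanishes near every $q\ne p$ with $y\in Q_q$. Given an integer $K$ and a radius $r_1$, choose radii $r_{i+1}<r_i/4$, $i<K$, so small that no square missing $y$ meets two of the annuli $\{r_i\le|z-y|\le2r_i\}$. This is possible because only finitely many squares exceed any given size.

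Let $\psi_i\colon\R^2\to[0,1]$ be smooth, equal to $1$ on $\D(y,r_i)$ and to $0$ outside $\D(y,2r_i)$, with $|\nabla\psi_i|\le2/r_i$. Then
\[
\int_{H'\cap D}|\nabla(\psi_i\circ\Phi)|^2+\sum_q(\diam\psi_i(Q_q))^2\le Cr_i^{-2}\mu(\D(y,3r_i))\le C.
\]
Consequently $\Psi=K^{-1}\sum\psi_i$ satisfies
\[
\int_D|\nabla(\zeta\,\Psi\circ\Phi)|^2+\sum_{q\ne p}\zeta(q)(\diam\Psi(Q_q))^2\le\frac CK+2\int_{\{|\Phi-y|\le2r_1\}}|\nabla\zeta|^2.
\]
Since $\Phi$ is holomorphic and non-constant, the right side is less than $\varepsilon_0$ when $K$ is large and $r_1$ is small.

We have $w_n\to h$ in energy, $I_q(w_n)\to I_q$ when $a_q>0$, and $\osc(w_n,\cdot)\to(a_q)$ in $\ell^2$. Hence $\zeta\,\Psi(w_n,v)$ satisfies \eqref{eq:barrier}, with $p_b=p$, for large $n$. The same $\zeta$ and $\Psi$ serve all pairs near $(p,y)$. By compactness of $(H\cap\cC)\times[0,1]\times\overline{v(H'\cap D)}$, finitely many choices suffice.

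For the first assertion use the same construction, with $\Phi(z)=z$ and with the disks $q\in H\cap\cC$ in place of the squares.
\end{proof}

\subsection{Construction of a circle model}\label{sec:construction}

\begin{proposition}\label{prop:retain}
Suppose that $\partial D$ has area zero. Let $u$ be normalized, and let $\cH_1$ be a cover whose closed holes avoid $z_0$ and $z_1$. There are a function $w\in\cW(u,\cH_1)$ with $E(w)\le E(u)+1$ and a conformal map $f(z)=z+O(1/z)$ from $D$ onto a circle domain, such that $w\circ f^{-1}$ satisfies \eqref{eq:ug} on almost every horizontal and almost every vertical line.
\end{proposition}

\begin{proof}
\emph{Step 1: the function $w$.} Put $u_0=u$. Suppose that $\cH_1,\dots,\cH_k$ and $u_0,\dots,u_{k-1}$ have been chosen. Denote the class and the infimum in \eqref{eq:class} by $\cW_k$ and $m_k$; we will have $u_{k-1}\in\cW_k$. Call $H\in\cH_k$ \emph{flat} if the extremal function $h$ of this class is constant in $H$. Let $\varepsilon_k\le1/k$ be as in Lemma \ref{lem:barrier} for all the other holes of $\cH_k$.

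In a flat hole all $a_p$ vanish, by \eqref{eq:flux}. There we replace $w_n$ by $(1-\zeta_H)w_n+\zeta_Hc_n$, where $c_n$ is the mean of $w_n$ over $H\setminus H'$. By the Poincar\'e inequality, the result is still a minimizing sequence in $\cW_k$. After monotonizing, we obtain $u_k\in\cW_k$ that is constant on $H'\cap D$ for each flat $H$ and satisfies
\[
E(u_k)<\min_{j\le k}(m_j+\varepsilon_j).
\]
This can be achieved because, inductively, $m_k\le E(u_{k-1})<m_j+\varepsilon_j$ for $j<k$.

Now choose $\cH_{k+1}$ of mesh less than $1/k$, with its closed holes inside the holes $H'$, $H\in\cH_k$. Take it so fine that each of its holes $S$ satisfies $\osc_Su_k\le\osc(u_k,x)+1/k$ for some $x\in\hat D$ within distance $1/k$ of $S$.

The constraints on paths make the $u_k$ locally equi-Lipschitz. So a subsequence converges locally uniformly to a locally Lipschitz function $w$ that satisfies the constraints of every $\cW_k$. By \eqref{eq:parallel}, $\nabla u_k\to\nabla w$ in $L^2$, and $\osc(u_k,\cdot)$ converges in $\ell^2$ to some $(c_p)$. For each end $p$ there are points $x_k\to p$ with $\osc(w,p)\le\osc(u_k,x_k)+1/k$. Since $(c_q)$ is square summable, this gives $\osc(w,p)\le c_p$. Hence
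\[
w\in\cW_k\quad\text{and}\quad E(w)\le m_k+\varepsilon_k\quad\text{for every }k.
\]
In particular, $E(w)\le E(u)+1$. We replace $w$ by its monotonization, which has the same properties. Note that $w$ is locally constant near the ends in every flat hole.

\emph{Step 2: an exhaustion.} For $H\in\bigcup_k\cH_k$ let $W_H$ be the identity map if $H$ is flat. Otherwise let $W_H=(w,v)$, where $v$ is the conjugate function belonging to $H$. By Lemma \ref{lem:barrier}, each $W_H$ has enough barriers. We fix these countably many barriers.

Consider $w$, the functions $\zeta_Hv$ for non-flat $H$, and the functions $\zeta_H\re z$ and $\zeta_H\im z$ for flat $H$. Let $V$ be one of the last three types. It has the property in Lemma \ref{lem:regular} (2); for the coordinate functions this holds because $D$ meets half-planes in connected sets. Hence $V$ is non-constant on $\partial H'$, and by analyticity it has only finitely many critical points along that curve.

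Let $x,y\in H'\cap D$ and $V(x)<s<t<V(y)$. By the property just mentioned, $x$ can be joined to a critical point within $\{V\le s\}$, and $y$ to another within $\{V\ge t\}$. Lemma \ref{lem:mono} (4) now gives
\begin{equation}\label{eq:control}
|V(x)-V(y)|\le\max_{V^*}|V^*(x)-V^*(y)|\qquad(x,y\in H'\cap D),
\end{equation}
where $V^*$ ranges over the finitely many monotonizations with critical base points.

List $w$ and all these functions $V^*$ as $U_1,U_2,\dots$. They are pairwise compatible. If one of two functions comes from a conjugate $v$, this is Lemma \ref{lem:regular} (3). The remaining cases follow because $\partial D$ has area zero and $w$ is locally constant near the ends in flat holes.

Apply Lemma \ref{lem:cover} (1) to $U_1,\dots,U_n$ with $\eta=1/n$. We obtain a finite set $F_n$ and a cover $\cG_n$. Let $G_n(p)$ be the hole of $\cG_n$ containing $p$. We take the holes about $F_n$ so small that
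\begin{equation}\label{eq:marked}
\sum_{p\in F_n}\big(\osc_{G_n(p)}b-\osc(b,p)\big)<\frac1n
\end{equation}
for $b=w$ and for the first $n$ barriers. By \eqref{eq:control}, for $b=w$ and for every barrier we also have
\begin{equation}\label{eq:unmarked}
\sum_{G\in\cG_n,\ G\cap F_n=\emptyset}(\osc_Gb)^2\longrightarrow0.
\end{equation}

Let $\Omega_n$ be the interior of the core of $\cG_n$. By Koebe's theorem there is a conformal map $f_n(z)=z+O(1/z)$ from $\Omega_n$ onto a circle domain. Let $B_n(p)$ be the disk that corresponds to $G_n(p)$. These disks lie in a fixed bounded set. After passing to a subsequence, $f_n$ converges to a conformal map $f$ of $D$.

\emph{Step 3: $B_n(p)\to\hat f(p)$ for every end $p$.} This will show that $f(D)$ is a circle domain. The argument is a variant of Schramm's; compare \cite[Theorem 3.2]{KN}. Let $B$ be a subsequential limit of $B_n(p)$. By considering the images of Jordan curves in $D$ that shrink to $p$, we see that $B\subset\hat f(p)$. If the inclusion is strict, there is a point $y\in\partial\hat f(p)$ with $d=\dist(y,B)>0$. Choose $x_j\in D$ with $f(x_j)\to y$, so that $x_j\to p$.

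Let $\kappa$ be a path in $D$ whose image under $f$ joins $\D(y,d/4)$ to $\infty$. Take $k$ so large that the hole $H\in\cH_k$ containing $p$ misses $\kappa$. We may assume that $W_H(x_j)$ converges. Let $b$ be one of our barriers that serves $p$ and this cluster value. Then $b=0$ on $\kappa$.

By Lemma \ref{lem:cover} (2) and \eqref{eq:control}, there is a connected open set $A\subset D$ on which $b=1$ and whose closure contains $p$ and infinitely many $x_j$. We take it so close to $p$ that $p_b\notin\overline A$ unless $p_b=p$. Fix $x\in A$ with $|f(x)-y|<d/4$. For each large $n$ there is a path in $A$ from $x$ to $G_n(p)$.

Let $n$ be large in the subsequence, and let $d/4<r<d/2$. The circle $\partial\D(y,r)$ misses $B_n(p)$. It meets $f_n(\kappa)$, where $b\circ f_n^{-1}=0$. It also meets the image of the path in $A$, or the disk of a hole that this path touches. Neither of these two intersection points lies in $B_n(p_b)$, so one of the two arcs between them avoids that disk. Hence
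\[
1\le\int_{\partial\D(y,r)\cap f_n(\Omega_n)}|\nabla(b\circ f_n^{-1})|\,ds+\sum_G\osc_Gb,
\]
where the sum is over the holes $G\not\ni p_b$ whose disks meet the circle. Integrating in $r$ and using \eqref{eq:fat}, we get
\[
1\le C_0\Big(\int_D|\nabla b|^2+\sum_{G\in\cG_n,\ p_b\notin G}(\osc_Gb)^2\Big)
\]
with an absolute constant $C_0$. By \eqref{eq:barrier}, \eqref{eq:marked}, and \eqref{eq:unmarked}, the right side is less than $C_0\varepsilon_0$ for large $n$. With $\varepsilon_0=1/C_0$ this is a contradiction.

\emph{Step 4: the inequality.} On every line, the increments of $w\circ f_n^{-1}$ are bounded by the integral of its gradient plus the sum of $\osc_Gw$ over the disks that are crossed. By \eqref{eq:marked}, \eqref{eq:unmarked}, and the Cauchy--Schwarz inequality, the hypotheses of Lemma \ref{lem:limit} are satisfied. That lemma finishes the proof.
\end{proof}

\subsection{Completion of the proof}

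\begin{proof}[Proof of Theorem \ref{thm:main}]
One implication is Proposition \ref{prop:sufficient}. For the other, suppose that $D$ is rigid. Then $\partial D$ has area zero \cite{You}. Indeed, a non-zero Beltrami coefficient on $\partial D$, extended by reflection in the circles, would produce a conformal map onto a circle domain that is not M\"obius.

First let $u$ be monotone and normalized. Apply Proposition \ref{prop:retain} with covers $\cH_1$ of mesh tending to $0$. By rigidity, the map $f$ is the identity each time. We obtain functions $w^j$ of bounded energy that satisfy \eqref{eq:ug} in $D$.

These functions converge pointwise to $u$. To see this, let $z\in D$ and $\delta>0$. Join $z$ to $z_0$ by a path in $\{u<u(z)+\delta\}$, and to $z_1$ by a path in $\{u>u(z)-\delta\}$. For large $j$ both paths lie in the core, and the constraints give $|w^j(z)-u(z)|\le\delta$.

Along a subsequence, $|\nabla w^j|$ converges weakly in $L^2(D)$ to some $G$, and $\osc(w^j,\cdot)$ converges weakly in $\ell^2(\cC)$ to some $(c_p)$. Integrating over rectangles as in the proof of Lemma \ref{lem:limit}, we obtain
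\[
|u(x)-u(y)|\le\int_{[x,y]\cap D}G\,ds+\sum_{p\cap[x,y]\ne\emptyset}c_p<\infty
\]
on almost every horizontal or vertical line. A segment with endpoints in $D$ projects to a Jordan arc in $\hat D$. So Lemma \ref{lem:arc} shows that $u$ satisfies \eqref{eq:ug}.

Finally, let $u\in\cD$ be arbitrary. Its monotonizations are normalized after an affine change, so the preceding case applies to them. By Lemma \ref{lem:mono} (2), on almost every horizontal or vertical line the increments of all monotonizations with base points in a countable dense set are bounded by the right side of \eqref{eq:ug} for $u$. Given $x,y$ on such a line with $u(x)<u(y)$, let the base points tend to $x$ and $y$. By Lemma \ref{lem:mono} (1) and (2), the increments tend to $u(y)-u(x)$. This proves \eqref{eq:ug} for $u$.
\end{proof}

\end{document}
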